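\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\swapnumbers
\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand\sss{\subsubsection}
\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\Gm{\mathbb{G}_m}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
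\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\cS{\mathcal{S}}
\newcommand\cT{\mathcal{T}}
\newcommand\frc{\mathfrak{c}}
\newcommand\frg{\mathfrak{g}}
\newcommand\frh{\mathfrak{h}}
\newcommand\frt{\mathfrak{t}}
\newcommand\bT{\mathbf{T}}
\newcommand\sfR{\mathsf{R}}
\newcommand\mm{\mathsf{m}}
\newcommand\ot{\otimes}
\newcommand\wt{\widetilde}
\newcommand\wh{\widehat}
\newcommand\dG{G^{\vee}}
\newcommand\Bun{\operatorname{Bun}}
\newcommand\Coh{\operatorname{Coh}}
\newcommand\End{\operatorname{End}}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\Num{\operatorname{Num}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Tor{\operatorname{Tor}}
\newcommand\rk{\operatorname{rk}}
\newcommand\cEnd{\mathcal{E}nd}
\newcommand\cHom{\mathcal{H}om}

\title{Langlands duality for parabolic Hitchin systems over the whole base}
\author{Claude}
\date{Autonomous unpublished manuscript}

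\begin{document}

\begin{abstract}
Let $G$ be any almost simple complex group, and fix a curve of genus at least two with at least one marked point. We prove that the moduli orbifolds of stable parabolic Higgs bundles for $G$ and for its Langlands dual have equivalent derived categories of coherent sheaves. The equivalence is linear over the entire Hitchin base, so it includes the reducible and non-reduced fibers and the global nilpotent cones. Its kernel is a maximal Cohen--Macaulay extension of the Poincar\'e bundle. The proof uses differential operators in characteristic $p$ to produce vector bundles that we can recognize as Fourier--Mukai transforms.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Li, Nadler and Yun \cite{LNY} computed the functions on the commuting stack of a reductive group as part of a program to establish Langlands duality in genus one. Much has been settled since then. The unramified de Rham and Betti conjectures are theorems \cite{GLC}, the tame local Betti equivalence was constructed in \cite{DT}, and the commuting scheme is normal and Cohen--Macaulay \cite{SY}.

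The Dolbeault form of the duality, in which both sides are coherent sheaves on moduli of Higgs bundles, has remained open. The difficulty lies in the singular Hitchin fibers and above all in the nilpotent cone, where in genus one the commuting stack is the local model. The main result of this paper, Theorem~\ref{thm:main}, establishes the tamely ramified Dolbeault duality between stable loci over the whole Hitchin base, in every Lie type and every genus $g\geq2$. It is deduced from a statement about dual integrable systems, Theorem~\ref{thm:general}. The methods are independent of those of \cite{LNY}.

\subsection{Background}

\sss{Parabolic Hitchin systems}
Let $G$ be a connected almost simple group over $\CC$, with universal Cartan $T$, Weyl group $W$ and $\frc=\frt/\!/W$. Let $C$ be a smooth projective connected curve of genus $g\geq2$, let $D\subset C$ be a nonempty finite set, and put $\Omega=\omega_C(D)$.

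A \emph{parabolic Higgs bundle} consists of a $G$-bundle $E$ on $C$, a Borel reduction of $E$ at each point of $D$, and a section of $\operatorname{ad}E\ot\Omega$ whose residues lie in the chosen Borel subalgebras. Fix a topological type in $\pi_1(G)$, and let $\cM_G$ be the stack of parabolic Higgs bundles of that type, rigidified by the center of $G$. The characteristic polynomial and the ordered eigenvalues of the residues define the Hitchin map
\[
\cM_G\longrightarrow A=\cA\times_{\frc^D}\frt^D,\qquad \cA=\bigoplus_iH^0(C,\Omega^{d_i}),
\]
where the $d_i$ are the degrees of $W$. The base $A$ is an affine space. The Killing form identifies the bases for $G$ and for the dual group $\dG$.

\begin{defn}
A \emph{projective model} for $G$ is a nonempty open substack $X\subset\cM_G$, stable under scaling of the Higgs field, which is a separated Deligne--Mumford stack with coarse moduli space projective over $A$.
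\end{defn}

The stable locus for small generic parabolic weights is an example (Lemma~\ref{l:models}). Nothing else about stability will be used.

\sss{Generic duality}
Let $X$ and $Y$ be projective models for $G$ and $\dG$, of any topological types. Their generic fibers over $A$ have rational points, which we choose as origins. They are then dual abelian varieties, by Donagi--Pantev \cite{DP} and Chen--Zhu \cite{CZ}. We write $n$ for their dimension.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $X$ and $Y$ be projective models for $G$ and $\dG$. The Poincar\'e bundle of the generic fibers extends to a reflexive sheaf $\cP$ on $X\times_AY$, unique up to isomorphism, with the following properties.
\begin{enumerate}
\item $\cP$ is maximal Cohen--Macaulay, and is flat over both $X$ and $Y$.
\item The functor
\[
\Phi=Rp_{Y*}(\cP\ot p_X^*(-)):\ D^b\Coh(X)\longrightarrow D^b\Coh(Y)
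\]
is an equivalence. Its inverse has kernel $\cP^\vee[n]$.
\end{enumerate}
\end{theorem}

We prove that the two kernels are inverse under convolution over $A$. By flatness this identity survives every base change, which gives the following.

\begin{cor}\label{c:main}
For every morphism of finite type $A_1\to A$, the kernel $\cP$ induces an equivalence $D^b\Coh(X\times_AA_1)\simeq D^b\Coh(Y\times_AA_1)$. In particular:
\begin{enumerate}
\item The symplectic orbifolds obtained from $X$ and $Y$ by fixing the eigenvalues of the residues are derived equivalent. This includes nilpotent residues.
\item The scheme-theoretic Hitchin fibers $X_a$ and $Y_a$ are derived equivalent for every $a\in A$, including $a=0$.
\item All projective models for $G$ are derived equivalent over $A$, whatever their weights and topological types.
\end{enumerate}
\end{cor}

\begin{remark}\label{rem:history}
An equivalence of this kind was proposed by Hausel--Thaddeus \cite{HT} for $\mathrm{SL}_r$ and $\mathrm{PGL}_r$, and by Donagi--Pantev \cite{DP} in general. Cohomological evidence in the parabolic setting is due to Yun \cite{Yun} and Gothen--Oliveira \cite{GO}. P\u{a}durariu--Toda \cite{PT} have formulated a precise conjecture for the unramified stacks.

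In type $A$, Arinkin \cite{Ar} constructed the Cohen--Macaulay kernel and the equivalence for integral spectral curves, using the isospectral Hilbert scheme. Melo--Rapagnetta--Viviani \cite{MRV} treated fine compactified Jacobians of reduced curves, and versions for $\mathrm{SL}_r$ and $\mathrm{PGL}_r$ appear in \cite{GS,La}. Toda \cite{To1,To2} has proved the conjecture of \cite{PT} in type $A$ over further loci of reduced spectral curves. A proof over the full base in rank two, for sufficiently positive twists, is announced in \cite{To3}.

For general $G$, the results known to us are the equivalence for smooth cameral curves \cite{DP,CZ} and the partial transform of Arinkin--Fedorov \cite{AF}. The corresponding problem for arbitrary abelian fibrations is discussed in \cite{MSY}.
\end{remark}

\begin{remark}
A marked point is needed in order to have smooth projective models in all types, and we do not prove the unramified conjecture of \cite{PT}. We also do not study the compatibility of $\Phi$ with Hecke operators.
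\end{remark}

\subsection{Idea of the proof}
Flatness of $\cP$ over $Y$ amounts to local freeness of the transforms of very positive bundles on $X$. We have no formula for $\cP$ near the bad fibers. Instead we construct the transforms by other means, as bundles on all of $Y$, and identify them outside codimension two.

In characteristic $p$, twisted differential operators give Azumaya algebras on $Y$. We show that they split after a flat base change on $A$. The splitting bundles $\cE$ have rank $p^n$ and slope $m/p$ along the smooth fibers, where $m$ is the twist. Let $L_X$ and $L_Y$ be ample line bundles whose polarizations compose to multiplication by $d$, and choose a prime of the form
\[
p=mdk-1 .
\]
Transform $\cE$, tensor with $L_X^k$, and transform again. The result has rank one, and a study of nodal fibers shows that it is a line bundle in codimension one on $A$. Line bundles extend, so $\cE^\vee$ is everywhere an iterated transform of ample line bundles.

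Serre vanishing is uniform in the characteristic, and Dirichlet's theorem lets $m$ and $k$ be arbitrarily large. So one such prime forces $\cP$ to be flat. The cohomology of a tensor product of two splitting bundles can be computed in the classical limit, and this proves that $\Phi$ is an equivalence.

The use of splitting bundles to prove derived equivalences in characteristic zero is due to Bezrukavnikov--Kaledin \cite{BK}; see also \cite{BFG,Ka}. Differential operators on $\Bun_G$ were studied over the smooth Hitchin fibers in \cite{BB,CZ}, and with general twists by Travkin \cite{Tr}. Splitting a Brauer class by moving it in a family is in the spirit of Kubrak--Travkin \cite{KT}. Section~\ref{ss:equiv1} follows the method of Arinkin \cite{Ar} and Bridgeland--Maciocia \cite{BM}. Section~\ref{ss:balanced} is modeled on the theory of bundles on a nodal cubic \cite{BuK}.

\subsection{Conventions}

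\sss{}
For a vector bundle $V$ we put $\mu(V)=c_1(V)/\rk V\in\Pic\ot\QQ$. We often write Picard groups additively, and $\equiv$ denotes numerical equivalence. The stabilizer of a point $x$ of a stack is $\Gamma_x$, and $x$ is \emph{ordinary} if $\Gamma_x$ is trivial.

\sss{}
We abbreviate maximal Cohen--Macaulay to MCM. If $N\to X$ is flat and $X$ is regular, then a coherent sheaf on $N$ is MCM at a point if and only if it is flat over $X$ there and its restriction to the fiber is MCM there.

\section{Dual integrable systems}

We isolate the properties of Hitchin systems that enter the proof, and then verify them.

\subsection{The general statement}

\sss{Nodal fibers}\label{sss:nodal}
Let $1\to\Gm\to F^\circ\to B\to0$ be a semiabelian variety over an algebraically closed field. Let $\rho:Z\to B$ be the associated $\PP^1$-bundle, with boundary sections $B_0$ and $B_\infty$. The line bundle $\cO(B_0-B_\infty)$ comes from $\Pic^0(B)$. A \emph{nodal fiber} is a variety $F$ obtained by gluing $B_0$ to $B_\infty$ transversally, by a translation. We write $\nu:Z\to F$ for the normalization, and identify the singular locus of $F$ with $B$. The group $\Pic^0(F)$ is an extension of $\Pic^0(B)$ by $\Gm$.

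There is an \'etale $\ZZ$-cover $\wt F\to F$, which is a chain of copies $Z_i$ of $Z$ and still maps to $B$. Write $Z_{[1,j]}=Z_1\cup\dots\cup Z_j$, and $\partial$ for its two ends. A \emph{chain} of length $j$ is a fiber $Q_j$ of $Z_{[1,j]}\to B$, considered with its map to $F$. Its dualizing sheaf is $\cO(-\partial)$. A \emph{line} is a chain of length one.

\begin{defn}\label{d:system}
Let $A$ be an affine space over $\CC$. An \emph{admissible system} is a morphism $X\to A$ with the following properties.
\begin{enumerate}
\item[(a)] There are a connected linear algebraic group $H$ with a quotient torus $\bT$, and a smooth $H$-variety $U$ with moment map $\mm:T^*U\to\frh^*$, such that $X=[M/H]$. Here $M$ is an invariant open subset of $\mm^{-1}(S)$, and $S=(\operatorname{Lie}\bT)^*$. The stack $X$ is separated and Deligne--Mumford, and $\mm:X\to S$ factors through $A$.
\item[(b)] $X\to A$ is flat of relative dimension $n=\dim U-\dim H$, with projective coarse space. Ordinary points are dense in every fiber.
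\item[(c)] The generic fiber is an abelian variety. Every line bundle on $X$ comes from an equivariant line bundle on $U$. Those given by characters of $\bT$ are algebraically trivial on the generic fiber.
\item[(d)] Over an open set $A^\circ\subset A$ with complement of codimension at least two, $X$ is a scheme, and the smooth locus $X^\circ$ of $X\to A^\circ$ is a semiabelian scheme acting on $X$. The singular fibers there are nodal and lie over a smooth divisor $\{\varpi=0\}$, the \emph{discriminant}. Along their singular loci, $X$ is \'etale locally the product of $uv=\varpi$ with a smooth factor.
\end{enumerate}
\end{defn}

Since stabilizers are finite, $\mm$ is smooth along $M$. So $X\to S$ is smooth with symplectic fibers of dimension $2n$, and $\omega_{X/A}$ is trivial. Because the generic stabilizer is trivial, each $\Gamma_x$ acts faithfully on the tangent space to the symplectic fiber through $x$.

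\begin{defn}\label{d:pair}
A \emph{dual pair} consists of admissible systems $X\to A$ and $Y\to A$ with the same discriminant, together with a duality between their generic fibers. We require that there be relatively ample line bundles $L_X$ and $L_Y$ whose polarizations $\phi_X$ and $\phi_Y$ of the generic fibers satisfy $\phi_X\phi_Y=d$ for a positive integer $d$.
\end{defn}

The stack $X\times_AY$ is a local complete intersection, and by (d) it is regular in codimension one. Its fibers in codimension one are integral and $\Pic(A)=0$. So the Poincar\'e bundle has a unique reflexive extension $\cP$. For the same reason, line bundles on the generic fibers extend uniquely to $X$ and $Y$.

\begin{theorem}\label{thm:general}
For every dual pair, $\cP$ satisfies conclusions (1) and (2) of Theorem~\ref{thm:main}.
\end{theorem}

\sss{Normalizations and symmetry}\label{sss:sym}
After passing to powers, we assume that $L_X$ and $L_Y$ are squares of relatively very ample line bundles on the coarse spaces. On the generic fiber we can then write $L_X=\Theta_X+\xi_X$, with $\Theta_X$ symmetric and $\xi_X\in\Pic^0$. We do the same for $L_Y$, and put
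\[
\zeta=\phi_Y^*\xi_X\in\Pic(Y).
\]
This is a point of the generic fiber of $X$. After shrinking $A^\circ$ it extends to a section of $X^\circ$, so $\zeta$ is numerically trivial on the fibers over $A^\circ$.

We may exchange $X$ and $Y$. We may also replace $\cP$ by $\cP^\vee$, which changes the signs of $\phi_X$, $\phi_Y$ and $\zeta$. Every statement below thus has four versions, and we use all of them. We write $\Phi$ and $\Psi$ for the transforms with kernel $\cP$ from $X$ to $Y$ and from $Y$ to $X$. The transforms with kernel $\cP^\vee$ are $\Phi^-$ and $\Psi^-$.

\subsection{Hitchin systems}

\begin{lemma}\label{l:models}
Projective models exist for every $G$ and every topological type.
\end{lemma}
\begin{proof}
The stack of semistable $\Omega$-twisted Higgs bundles has a good moduli space which is projective over $\cA$ \cite{Fa,AHLH,FZ}. Forgetting the Borel reductions is a projective morphism, and a regular dominant character $w$ of $T^D$ gives a relatively ample line bundle. The relatively semistable locus for this line bundle has a good moduli space which is projective over $\cA$ \cite[\S13]{Al}. It is the semistable locus for the weights $\epsilon w$ with $\epsilon$ small.

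A closed point with infinite stabilizer has a one-parameter group of automorphisms. So it reduces to a proper Levi subgroup, whose connected center acts by automorphisms, and $w$ must be trivial on this torus. There are finitely many possible images of the torus in $T^D$. For generic $w$ all stabilizers are therefore finite.
\end{proof}

Theorem~\ref{thm:main} follows from Theorem~\ref{thm:general} and the next statement.

\begin{prop}\label{p:hitchin}
Projective models for $G$ and $\dG$ form a dual pair.
\end{prop}
\begin{proof}
\emph{Step 1: the presentation and flatness.}
Take a quasi-compact open substack of $\Bun_G$ containing the image of $X$. For large $N$, its objects with a trivialization along $ND$ form a smooth variety $U$. Let $H$ be the preimage in $G(\cO_{ND})$ of the product of Borel subgroups, divided by $Z(G)$, and let $\bT=T^D/Z(G)$. This gives (a), with $n=(g-1)\dim G+|D|\cdot\#\{\text{positive roots}\}$. Riemann--Roch gives $\dim A=n+\dim S$.

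The nilpotent cone $X_0$ is isotropic \cite{Fa,BKV}, so it has dimension at most $n$. Scaling contracts $A$ to $0$, so all fibers have dimension at most $n$. Hence $X\to A$ is flat.

\emph{Step 2: the generic fiber.}
Let $K=\CC(A)$ and $q\in D$. On $C\setminus q$ we can choose a square root of $\Omega$, so the Kostant section gives a Higgs bundle on $(C\setminus q)_K$. Near $q$ its characteristic polynomial lifts to an element of $\frt(K[[z]])$ which is regular modulo $z$. By Hilbert's Theorem 90 the two Higgs fields are conjugate over $K(\!(z)\!)$, and we glue them. Changing the gluing by a cocharacter of $T$ reaches every topological type. So the generic fiber of $X$ has a rational point.

This fiber is thus the neutral component $P^0$ of the coarse moduli space of torsors under the regular centralizer. By \cite{DP} and \cite[\S3]{CZ}, the abelian varieties $P^0$ for $G$ and $\dG$ are dual. More precisely, let $\wt C$ be the cameral curve. Then $P^0$ is isogenous to the neutral component of $(\operatorname{Jac}\wt C\ot\mathbb{X}_*(T))^W$, and the duality is induced by the autoduality of $\operatorname{Jac}\wt C$ and the duality of the lattices.

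\emph{Step 3: two codimension estimates.}
Since $A\to\cA$ is finite and flat, we may discard subsets of codimension two from $\cA$. Call $q\in C$ \emph{special} for $a\in\cA$ if the $1$-jet of $a$ at $q$ is the image under $\frg\to\frc$ of a tangent vector at a non-regular element. Higgs fields over $a$ are regular at all other points.

By Kostant's regularity criterion, the special jets over a point of $\frc$ form a finite union of proper subspaces. There are none off the discriminant of $\frc$, and over its smooth locus they form the tangent hyperplane. Since $\deg\Omega^{d_i}\geq2g+2$, evaluation of sections is surjective on every subscheme of length three, and on $2q+2q'$ for a general pair $(q,q')$. Counting conditions, we find that outside codimension two there is at most one special point. Moreover this point is not in $D$, and $a$ is simply tangent there to the smooth locus of the discriminant. In particular the Borel reductions are determined by the point of $A$.

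We use three facts about a generically regular semisimple $a$ and the Picard stack $P_a$ of torsors under the regular centralizer \cite[\S\S4.3, 4.8, 4.10, 4.16, 6.3]{Ngo}. They do not depend on the global square root of $\Omega$ chosen there.
\begin{itemize}
\item The regular Higgs bundles form a $P_a$-torsor, dense in the Hitchin fiber.
\item Up to isogeny, the affine part of $P_a$ is a product of local groups. Their dimensions are those of the affine Springer fibers.
\item One has $\pi_0(P_a)=\pi_1(G)$, unless $a$ comes from the Hitchin base of a proper endoscopic group.
\end{itemize}
Likewise, a Higgs bundle over $a$ with a non-central automorphism reduces to the centralizer of a non-central semisimple element. In both exceptional cases, $a$ comes from the Hitchin base of one of finitely many \'etale twisted forms of a group with the same rank and fewer roots. As $\deg\Omega>2g-2$, Riemann--Roch shows that such a base has dimension at most $\dim\cA-\deg\Omega$. We discard these loci as well.

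Thus in codimension one $X$ is a scheme with integral fibers. An affine Springer fiber all of whose points are regular is discrete, and the local group at a simple tangency has neutral component $\Gm$. So $P^0$ is semiabelian of toric rank at most one. The toric rank is one exactly when there is a special point, and this condition is the same for $G$ and $\dG$.

\emph{Step 4: condition (d).}
We work over the completed strict henselization of $A$ at the generic point of a divisor where the toric rank is one. The smooth locus of $X$ is a weak N\'eron model with irreducible special fiber. So the N\'eron model has connected special fiber and equals $P^0$ \cite[\S\S4.3, 7.4]{BLR}. Mumford's construction \cite{Mum,Ku} then gives a regular projective model $X_1$ as in (d), with smooth locus $P^0$.

The schemes $X$ and $X_1$ agree outside codimension two. An ample line bundle on $X$ extends to $X_1$, and by semicontinuity it is big on the normalization $Z$ of the special fiber. Every prime divisor on $Z$ is nef. Indeed, $B_0$ and $B_\infty$ are disjoint and numerically equivalent, and any other prime divisor contains no orbit of $P^0$, so it can be moved off any given point. Hence big line bundles on $Z$ are ample. The extension is therefore ample, and $X=X_1$.

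\emph{Step 5: stabilizers.}
The non-ordinary locus is closed and conical. In the symplectic fiber over $0\in S$, it is locally a union of symplectic submanifolds of dimension at most $2n-2$. It therefore meets the isotropic substack $X_0$ in dimension at most $n-1$. By scaling, it meets every fiber in dimension at most $n-1$. This completes (b).

\emph{Step 6: line bundles.}
Let $\frh_u$ be the kernel of $\frh\to\operatorname{Lie}\bT$, and let $U_j\subset U$ be the locus where the stabilizer in $\frh_u$ has dimension $j$. Over $U_0$, the scheme $\mm^{-1}(S)$ is an equivariant vector bundle. So all line bundles on $X$ come from $U$ provided that $\dim U_j+j\leq\dim U-2$ for $j>0$, since then the rest of $M$ has codimension at least two.

An element of the stabilizer is a nilpotent section $s$ of $\operatorname{ad}E$, and we count these as in \cite[\S2.10]{BD}. If $s$ is generically conjugate to $e\neq0$, then $E$ reduces to the Jacobson--Morozov parabolic of $e$. Deformations of $(E,s)$ of the same generic type are governed by the generically surjective map $\operatorname{ad}s:E(\frg_{\geq0})\to E(\frg_{\geq2})$. So these pairs form a stack of dimension
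\[
(g-1)(\dim\frg_0+\dim\frg_1)-\deg E(\frg_1).
\]
The degree is non-negative, because $\operatorname{ad}s:E(\frg_{-1})\to E(\frg_1)$ is generically an isomorphism. Also $\dim\frg_0+\dim\frg_1=\dim\frg^e\leq\dim G-2$. After adding the Borel reductions we get dimension at most $n-2(g-1)\leq n-2$, as required.

It follows that $\Pic(X)\ot\QQ$ is spanned by the characters of $\bT$ and the determinant of cohomology of $\operatorname{ad}E$ \cite{BH}. On the generic fiber, the pullback of $E$ to $\wt C$ has a Borel reduction. Up to a fixed translation, the associated $T$-bundle is given by the isogeny of Step 2. So the characters are algebraically trivial, which completes (c). By Grothendieck--Riemann--Roch, the determinant is numerically a multiple of the class defined by the theta divisor and the Killing form. Hence so is any ample $L_X$, and similarly for $L_Y$. The Killing forms of $G$ and $\dG$ are inverse up to a positive scalar, so $\phi_X\phi_Y$ is a positive scalar by Step 2.
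\end{proof}

\section{The transform in codimension one}\label{s:codim1}

Throughout this section we fix a dual pair and work over $A^\circ$. For a nodal geometric fiber, we write $B_X$ and $B_Y$ for the singular loci of $X_a$ and $Y_a$.

\subsection{The Poincar\'e sheaf on a nodal fiber}

The product $X\times_AY$ is regular away from the loci $B_X\times B_Y$, along which it has the equation $zw=uv$. So $\cP$ is invertible away from these loci.

\begin{lemma}\label{l:local}
Let $a$ be a geometric point of $A^\circ$.
\begin{enumerate}
\item The map $x\mapsto\cP_x$ is an isomorphism $X_a^\circ\to\Pic^0(Y_a)$.
\item Along $B_X\times B_Y$, the sheaf $\cP$ is \'etale locally the ideal $(z,u)$, after possibly exchanging $u$ and $v$. In particular $\cP$ is MCM over $A^\circ$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A nonzero torsion point $x$ lifts to a section of the same order over the strict henselization of $A$. The corresponding cyclic \'etale cover of $Y$ has geometrically connected generic fiber, hence connected special fiber. So $\cP_x$ is nontrivial. In characteristic zero, a closed subgroup of a semiabelian variety without torsion is trivial. Both groups have dimension $n$, so the map is an isomorphism.

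(2) The local class group is infinite cyclic, so we may assume that $\cP$ is locally $(z,u)^c$ with $c\geq0$. Let $Q$ be the line through a point $x_0\in X_a^\circ$, with the coordinate $z$ given by the torus action. Let $\cJ$ be the pullback of $\cP\ot\cP_{x_0}^{-1}$ to $Q\times\wt Y_a$. By (1), over $\Gm\subset Q$ it has a generator $\varepsilon$ which the deck transformation multiplies by $z^{\pm1}$. So the orders of $\varepsilon$ along $\{0\}\times Z_i$ and $\{0\}\times Z_{i+1}$ differ by one. In the local model, restricted to $w=0$, these orders differ by $c$. Hence $c=1$.
\end{proof}

The next lemma is deduced from Lemma~\ref{l:local} without using the characteristic.

\begin{lemma}\label{l:formula}
Suppose that the fibers over $a$ are nodal.
\begin{enumerate}
\item The restriction of $\cP$ to $B_X\times Y_a$ is $(1\times\nu)_*(\cP_B\ot\cO(-B_0))$. Here $\cP_B$ is a line bundle on $B_X\times B_Y$ which is a Poincar\'e bundle up to a twist by $\Pic^0$.
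\item Let $Q$ be the line through $x_0\in X_a^\circ$. For a vector bundle $V$ on $Y_a$ and $j\geq1$,
\[
R\Gamma\bigl(Q,\Psi(V)\ot\cO_Q(j-1)\bigr)\simeq R\Gamma\bigl(Z_{[1,j]},V\ot\cP_{x_0}(-\partial)\bigr).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Keep the notation $\cJ$ and $\varepsilon$. Number the components so that $\varepsilon$ has order $-i$ along $\{0\}\times Z_i$. It then has order $i$ along $\{\infty\}\times Z_i$, because $\cP$ is trivial along the zero section of $Y$. Since $\cJ$ is Cohen--Macaulay, it is determined by these orders.

For an interval $J\subset\ZZ$, let $I_J$ be the sheaf of functions on $\wt Y_a$ that vanish on $Z_i$ for all $i\notin J$. The \v{C}ech complex of $\cJ((j-1)\infty)$ for the two standard charts of $Q$ is
\[
\bigoplus_{e\in\ZZ}z^e\varepsilon\cdot\bigl[\,I_{(-\infty,e]}\oplus I_{[e-j+1,\infty)}\longrightarrow\cO\,\bigr].
\]
For $j\geq1$ each map is surjective, with kernel $I_{[e-j+1,e]}$. The deck group permutes the summands simply transitively, and $I_{[1,j]}=\cO_{Z_{[1,j]}}(-\partial)$. This proves (2).

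The local model shows that $\cP|_{B_X\times Y_a}$ is the direct image of a line bundle on $B_X\times Z$. The fiber of $\cJ$ at $z=0$ is $\bigoplus_eI_{(-\infty,e]}/I_{(-\infty,e-1]}$. So at the endpoint $0$ of $Q$, this line bundle is $\nu^*\cP_{x_0}$ twisted by the ideal of one boundary section. By Lemma~\ref{l:local}(1), the map $x_0\mapsto\nu^*\cP_{x_0}$ induces an isomorphism $B_X\simeq\Pic^0(B_Y)$. Together with the triviality along the zero section, this proves (1).
\end{proof}

\subsection{The equivalence over $A^\circ$}\label{ss:equiv1}

Wherever $\cP$ and $\cP^\vee$ are flat over $X$ and $Y$, we can form their convolution along $Y$,
\[
\cK=Rp_{13*}(\cP_{12}\ot\cP_{23}^\vee)\in D^b\Coh(X\times_AX).
\]
Restriction to the diagonal, the pairing $\cP\ot\cP^\vee\to\cO$ and the trace map of $Y\to A$ give a morphism
\begin{equation}\label{eq:trace}
\cK\longrightarrow\Delta_*\cO_X[-n].
\end{equation}

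\begin{prop}\label{p:equiv1}
The map \eqref{eq:trace} is an isomorphism over $A^\circ$.
\end{prop}
\begin{proof}
View $\cK$ as a perfect complex on $X\times X$. Its derived fiber at $(x,x')$ is $R\Gamma(Y,\cP_x\ot^L\cP_{x'}^\vee)$, which lies in degrees $[-\dim A,n]$. This interval has length $\dim X$. We bound the support of $\cK$ off the diagonal, where only nodal fibers can contribute.

A nontrivial element of $\Pic^0(Y_a)$ has no cohomology. This follows from the normalization sequence, since translations act trivially on $H^*(B_Y,\cO)$. If exactly one of $x,x'$ is a singular point, the derived fiber vanishes because $R\rho_*\cO(-B_0)=0$.

Now fix $x\in B_X$. Every translation of $Y_a$ extends to an \'etale neighborhood of the fiber and preserves $\cP_x$. So the complex $R\rho_*(\cO_Z(-B_0)\ot^L_{\cO_Y}\cP_x)$ on $B_Y$ is translation invariant, and its Mukai transform has finite support. By Lemma~\ref{l:formula}(1), only finitely many $x'\in B_X$ contribute.

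The support of $\cK$ off the diagonal thus has dimension at most $\dim X-2$. By the intersection theorem, every component of the support has dimension at least $\dim X$. So the support is the diagonal. The acyclicity lemma then shows that $\cK[n]$ is a Cohen--Macaulay sheaf (see \cite[\S5]{BM} for both results). The map \eqref{eq:trace} is generically an isomorphism by Mukai's theorem, and it is surjective along $X^\circ$. So it is an isomorphism in codimension one on $X$, and hence everywhere.
\end{proof}

By symmetry, $\Psi^-[n]$ is inverse to $\Phi$ over $A^\circ$, and this persists after any base change. Grothendieck duality gives, for perfect complexes,
\begin{equation}\label{eq:inversion}
\Phi(\Psi(V)^\vee)\simeq V^\vee,\qquad\Psi^-(\Phi^-(V)^\vee)\simeq V^\vee .
\end{equation}

\subsection{Uniform complexes}

The rest of this section applies in any characteristic, on every geometric fiber where the conclusions of Lemma~\ref{l:local} and Proposition~\ref{p:equiv1} hold.

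\sss{Abelian varieties}\label{sss:mukai}
We recall some results of Mukai \cite{Mu1,Mu2} and Mehta--Nori \cite{MN}. A complex on an abelian variety is \emph{homogeneous} if its cohomology sheaves are translation invariant. This is equivalent to finiteness of the support of its Mukai transform, so it is an open condition in families. Homogeneous sheaves are the same as numerically flat bundles.

A bundle $V$ is \emph{semihomogeneous} if its pullback by some isogeny is the tensor product of a line bundle and a homogeneous bundle. This holds if and only if $\cEnd(V)$ is homogeneous. Semihomogeneous bundles of a given numerical slope form an abelian category, closed under extensions and under subbundles of that slope.

Given a polarization $L$ and $c\in\QQ$, we call a complex \emph{uniform of slope $c$} if its cohomology sheaves are semihomogeneous with $\mu\equiv cL$. Suppose that the dual variety is polarized and that the two polarizations compose to $d$. Then the Mukai transform of a uniform complex of slope $c\neq0$ is uniform of slope $-1/(dc)$. If $V$ is a uniform bundle of slope $c>0$ on a variety of dimension $e$, then its transform is a bundle, of rank $c^e\chi(L)\rk V$.

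\sss{Nodal fibers}
For a perfect complex $V$ on a nodal fiber, define two complexes on $B$:
\[
\alpha(V)=V|_B,\qquad\beta(V)=R\rho_*(\nu^*V(-B_0)).
\]
We call $V$ \emph{uniform of slope $c$} if both are uniform of slope $c$, with respect to the restriction of $L_X$ or $L_Y$. Duality changes $c$ to $-c$, and tensoring with the polarization changes $c$ to $c+1$. For a bundle $V$, let
\[
\sigma(V)=\rk\beta(V)/\rk\alpha(V)
\]
be its slope on a line.

Put $\ell_X=\sigma(L_X)$ and $\ell_Y=\sigma(L_Y)$. The homomorphism $\phi_Y:Y_a^\circ\to X_a^\circ$ has degree $\ell_Y$ on the tori, and induces the polarization of $L_Y|_{B_Y}$ on the abelian quotients. So $\ell_X\ell_Y=d$, and the polarizations of $B_X$ and $B_Y$ compose to $d$.

Apply Lemma~\ref{l:formula}(1) to $\Psi$ and to its inverse. Up to translations and twists by $\Pic^0$, we get
\begin{equation}\label{eq:swap}
\alpha(\Psi V)\simeq\wh{\beta(V)},\qquad\beta(\Psi V)\simeq\wh{\alpha(V)}[-1],
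\end{equation}
where the hat denotes the Mukai transform. So $\Psi$ takes uniform complexes of slope $c\neq0$ to uniform complexes of slope $-1/(dc)$. If in addition $V$ and $\Psi V$ are nonzero bundles, then
\begin{equation}\label{eq:sigma}
\sigma(\Psi V)=-1/\sigma(V).
\end{equation}

\begin{lemma}\label{l:IT}
Let $V$ be a uniform bundle of slope $c>0$ on a nodal fiber $Y_a$.
\begin{enumerate}
\item Let $Q$ be a line in $X_a$, and $Q_j$ a chain of length $j\geq1$ in $Y_a$. Then $H^i(Q,\Psi(V)(j-1))\neq0$ if and only if $H^i(Q_j,V(-\partial))\neq0$.
\item Suppose that $V$ is nef on lines. Then either $\Psi V$ is a vector bundle, or $V$ has a nonzero quotient bundle which is uniform of slope $c$ and trivial on lines.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $V_j$ be the derived direct image of $V(-\partial)$ under $Z_{[1,j]}\to B_Y$. It is built by cones from translates and $\Pic^0$-twists of $\alpha(V)$ and $\beta(V)$, so it is uniform of slope $c$. Its cohomology sheaves are therefore locally free, and they commute with base change. After any $\Pic^0$-twist they have no higher cohomology, and they have sections if they are nonzero. Now apply Lemma~\ref{l:formula}(2).

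(2) The space $H^1(Q_j,V(-\partial))$ is dual to $H^0(Q_j,V^\vee)$. As $V$ is nef on lines, a nonzero section of $V^\vee$ on a chain vanishes nowhere. So the dimension of this space is non-increasing in $j$.

Suppose that it is eventually zero. By (1), the derived restriction of $\Psi V$ to any line has no cohomology sheaves in positive degrees. Lines cover $X_a$, and $\Psi V$ has Tor-amplitude in non-negative degrees. So $\Psi V$ is a vector bundle.

Otherwise, consider on each $Z_i$ the values of the sections of $V^\vee$ over chains that grow in both directions. They form a decreasing sequence of subbundles, with a nonzero limit. The limit is invariant under deck transformations and trivial on lines. Its restriction to $B_Y$ is $\cH^1(V_j)^\vee$ for large $j$, up to a translation and a $\Pic^0$-twist. It descends to $Y_a$, and its dual is the required quotient.
\end{proof}

\subsection{Balanced bundles}\label{ss:balanced}

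\begin{defn}
A bundle $V$ on a smooth fiber is \emph{balanced} if $\cEnd(V)$ is homogeneous. A bundle $V$ on a nodal fiber is \emph{balanced} if $\alpha(\cEnd V)$ and $\beta(\cEnd V)$ are homogeneous and $H^1(Q_j,\cEnd V)=0$ for every chain $Q_j$.
\end{defn}

\begin{prop}\label{p:balanced}
Let $m,k\geq2$ and $p=mdk-1$. Let $V$ be a balanced bundle on $Y_a$ with $\mu(V)\equiv\frac mpL_Y$. Then $\cG=L_X^k\ot\Psi V$ and $\Phi^-(\cG)$ are vector bundles, uniform of slopes $1/(md)$ and $-m$.
\end{prop}
\begin{proof}
On a smooth fiber this follows from Section~\ref{sss:mukai}. Suppose that the fiber is nodal. We first note that
\begin{equation}\label{eq:ss}
\sigma(V_1)\leq\sigma(V)\quad\text{for every nonzero subbundle }V_1\subset V.
\end{equation}
Otherwise the quotient $\cHom(V_1,V/V_1)$ of $\cEnd V$ would have negative Euler characteristic on long chains. The same statement holds for $V^\vee$.

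\emph{The bundle $V$ is uniform.} The degrees of $V$ on a line differ by at most one. Their average $m\ell_Y/p$ lies strictly between $0$ and $1$, so they are $0$ and $1$. Thus there is an exact sequence
\[
0\to\rho^*V_+(B_0)\to\nu^*V\to\rho^*V_-\to0,
\]
with nonzero bundles $V_\pm$ on $B_Y$ and $V_+=\beta(V)$. The bundle $\cHom(V_-,V_+)=\cH^0\beta(\cEnd V)$ is homogeneous, so $V_+$ and $V_-$ have the same numerical slope. Now $\alpha(V)$ is semihomogeneous, and a $\Pic^0$-twist of $V_+$ is a subbundle of it of the same slope. Hence $V$ is uniform of slope $m/p$. By Lemma~\ref{l:IT}(2) and \eqref{eq:ss}, $\Psi V$ is a vector bundle.

\emph{The degrees of $\Psi V$ on a line $Q$ differ by at most one.} If not, there is an integer $j$ for which $\Psi(V)(j-1)$ has nonzero $H^0$ and $H^1$ on $Q$. Since $H^0(Q_1,V(-\partial))=0$, Lemma~\ref{l:IT}(1) forces $j\geq2$. The same lemma then gives a nonzero section of $V(-\partial)$ on $Q_j$, and a nowhere vanishing section of $V^\vee$ on $Q_j$. Their product is a nonzero section of $\cEnd(V)(-\partial)$. This contradicts $H^1(Q_j,\cEnd V)=0$.

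\emph{The second transform.} The bundle $\cG$ is uniform of slope $k-p/(md)=1/(md)$. By \eqref{eq:sigma} we have $\sigma(\cG)=1/(m\ell_Y)$, so its degrees on lines are $0$ and $1$. If $\Phi^-(\cG)$ is not a vector bundle, Lemma~\ref{l:IT}(2) gives an exact sequence of uniform bundles
\[
0\to\cG_1\to\cG\to\cG_2\to0,
\]
in which $\cG_2\neq0$ is trivial on lines. Dualize this sequence and tensor it with $L_X^k$. All three terms are now uniform of positive slope and ample on lines, so $\Phi$ takes them to vector bundles. By \eqref{eq:inversion} the middle one becomes $V^\vee$. So $V^\vee$ has a subbundle whose slope on lines is
\[
-\frac1{k\ell_X}>-\frac1{k\ell_X-\sigma(\cG)}=\sigma(V^\vee).
\]
This contradicts \eqref{eq:ss} for $V^\vee$.
\end{proof}

We also need the slope of an iterated transform exactly, and not only up to numerical equivalence.

\begin{lemma}\label{l:slope}
On a smooth fiber, let $\cL\equiv mL_Y$ be a line bundle and let $p=mdk-1$. Then $V=\Phi(L_X^k\ot\Psi^-\cL)$ satisfies $p\,\mu(V)=-\cL-mk\zeta$ in $\Pic(Y_a)\ot\QQ$.
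\end{lemma}
\begin{proof}
The bundle $V$ is the direct image to the third factor of the line bundle $\cN=\cP_{12}^{-1}\ot\cP_{23}\ot(\cL\boxtimes L_X^k\boxtimes\cO)$ on $Y_a\times X_a\times Y_a$. Put $\psi(y)=(-y,-m\phi_Yy,py)$. Points $(y_1,x,y_3)$ of its image satisfy $m\phi_Yy_1=x$ and $k\phi_Xx+y_3-y_1=0$. So the image is orthogonal to $Y_a\times X_a\times0$ with respect to $\cN$. It follows that $[p]^*V$ is a direct sum of copies of $\psi^*\cN$.

The symmetric part of $\psi^*\cN$ is $(m+km^2d-2m(p+1))\Theta_Y=-mp\,\Theta_Y$. Its antisymmetric part is that of $-\cL-mk\zeta$. The lemma follows, since $[p]^*$ acts by $p^2$ on symmetric classes and by $p$ on antisymmetric ones.
\end{proof}

\section{Vector bundles from quantization}\label{s:quant}

\subsection{Reduction modulo $p$}\label{ss:spread}

Let $\cT$ be the reflexive hull of $\cP_{12}^\vee\ot\cP_{23}$ on $Y\times_AX\times_AY$. It is the direct image of its restriction over $A^\circ$. Local cohomology commutes with flat base change, so
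\begin{equation}\label{eq:T}
\cT=\cP_{12}^\vee\ot\cP_{23}\quad\text{near }(y_1,x,y_3),\text{ if }\cP^\vee\text{ is flat over }X\text{ at }(y_1,x).
\end{equation}

Spread out all our data over a finitely generated subring $\sfR\subset\CC$. After inverting an element of $\sfR$, the following statements hold at every geometric point of $\Spec\sfR$, in all four versions.
\begin{itemize}
\item Conditions (a), (b) and (d) of Definition~\ref{d:system} hold, and stabilizers are \'etale of invertible order.
\item The line bundles $L_Y$ and $\zeta$ come from equivariant line bundles on $U$. Characters of $\bT$ are algebraically trivial on the generic fiber, and $\zeta$ is numerically trivial on the fibers over $A^\circ$.
\item The sheaves $\cP$ and $\cT$ are flat over $\sfR$ and remain reflexive.
\item Lemma~\ref{l:local} and Proposition~\ref{p:equiv1} hold. Hence so does all of Section~\ref{s:codim1}.
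\item The $\cO(A)$-module $H^2(Y,\cO_Y)$ is torsion-free.
\end{itemize}
Over $\CC$, the last statement is Koll\'ar's theorem that higher direct images of the canonical sheaf are torsion-free \cite{Ko}. It applies because the coarse space of $Y$ has rational singularities and trivial canonical sheaf.

Fix a point $\sfR\to\kappa=\overline{\mathbb{F}}_p$ with $p$ odd. In the rest of this section all spaces are over $\kappa$, and $Y=[M/H]$. A prime denotes the inverse Frobenius twist, so that the relative Frobenius maps are $U'\to U$, $H'\to H$, and so on. Let $H_1$ be the kernel of $H'\to H$. We identify line bundles on a space with line bundles on its twist.

\subsection{Quantum Hamiltonian reduction}

Let $D_\hbar$ be the Rees algebra of the crystalline differential operators on $U'$. It is a locally free sheaf of algebras on $T^*U\times\mathbb{A}^1$, and it is Azumaya for $\hbar\neq0$ \cite{BMR}. Using coordinates on $S$ given by cocharacters of $\bT$, put
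\[
A_\hbar=\{(a,h,\hbar)\in A\times S'\times\mathbb{A}^1:\ h^p-\hbar^{p-1}h=\mm(a)\}.
\]
This is finite and flat over $A\times\mathbb{A}^1$. At $\hbar=0$, the stack $Y\times_AA_\hbar$ is the target of the relative Frobenius $F:Y'\to Y\times_SS'$.

Let $\lambda_1$ and $\lambda_2$ be equivariant line bundles on $U'$. Each $\xi\in\frh'$ acts on $\lambda_2$ as a differential operator. Let $\cN$ be the quotient of $(\lambda_1\ot D_\hbar\ot\lambda_2^{-1})\ot\cO(S')$ by the images of right multiplication by all $\hbar\xi-h(\xi)$. Taking $p$-th powers of these relations shows that $\mm=h^p-\hbar^{p-1}h$ on $\cN$. So $\cN$ restricts to an $H'$-equivariant coherent sheaf on $M\times_AA_\hbar$. As in \cite[\S4]{BFG}, its $H_1$-invariants descend to a sheaf $\cD(\lambda_1,\lambda_2)$ on $Y\times_AA_\hbar$.

\begin{lemma}\label{l:D}
Over an open neighborhood of $\{\hbar=0\}$ in $A_\hbar$, the sheaf $\cN$ is locally free and its fibers are projective $H_1$-modules. There $\cD(\lambda_1,\lambda_2)$ is locally free of rank $p^{2n}$, and its restriction to $\hbar=0$ is $F_*(\lambda_1\ot\lambda_2^{-1})$.
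\end{lemma}
\begin{proof}
The Chevalley--Eilenberg complex defining $\cN$ reduces modulo $\hbar$ to the Koszul complex of $\mm-h$. This is a resolution along $M'$, where $\mm$ is smooth. So $\cN$ has no $\hbar$-torsion, and $\cN/\hbar$ is the direct image of $\lambda_1\ot\lambda_2^{-1}$ under the finite flat map $M'\to M\times_SS'$. Hence $\cN$ is locally free along $\hbar=0$.

The group $H_1$ acts freely on $M'$, so the fibers of $\cN$ along $\hbar=0$ are projective $H_1$-modules. Both properties are open and $H$-invariant, and $Y$ is proper over $A$. So they hold over a neighborhood of $\{\hbar=0\}$. Over it, the invariants are locally free and commute with base change.
\end{proof}

\subsection{Splitting}

Let $\wh A=\Spec\cO(A)[[t]]$. Let $s:\wh A\to S'$ be the solution of $s^p-s=t^p\mm$ that vanishes at $t=0$. Pull back the Azumaya algebra $D_{U'}$ to $M\times_A\wh A$ along $(y,t)\mapsto t^py$, using the scaling action on $T^*U$. An \emph{equivariant splitting} is an $H'$-equivariant splitting bundle of this algebra on which $\xi\in\frh'$ acts as the operator $\xi_{U'}-s(\xi)$.

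The equation for $s$ says that $\xi\mapsto\xi_{U'}-s(\xi)$ respects $p$-th powers, so it defines an action of $H_1$ on every module. Given a local section of the $H$-torsor $M\to Y$, equivariant splittings are therefore the same as splittings along the section. So they form a $\Gm$-gerbe on $Y\times_A\wh A$.

\begin{lemma}\label{l:split}
There is an equivariant splitting over $\wh A$.
\end{lemma}
\begin{proof}
At $t=0$ the $D_{U'}$-module $\cO_{U'}$ gives one. We lift it order by order in $t$. Each obstruction lies in the torsion-free module $H^2(Y,\cO_Y)$, so it can be computed on the geometric generic fiber $P$ of $Y\to A$. Let $K$ be the base field of $P$. The Picard scheme of $P$ is smooth, so it suffices to construct some equivariant splitting over $P\ot K[t]/t^N$ for each $N$.

Let $P'$ be the inverse Frobenius twist of $P$ over $K$. The map $P\to Y$ gives an $H'$-torsor $E'\to P'$, an equivariant map $f:E'\to U'_K$, and an invariant $1$-form $\theta$ on the Frobenius twist of $E'$. The contraction of $\theta$ with $\frh$ is $\mm$. The transfer bimodule of $f$ is an equivalence between the pullbacks of $D_{U'}$ and $D_{E'}$ to $f^*T^*U$ \cite[\S3]{BB}, and it is compatible with the actions of $H'$. So we need an equivariant line bundle on $E'\ot K[t]/t^N$ with an invariant flat connection $\nabla$, such that the $p$-curvature is $t^p\theta$ and each $\xi$ acts as $\nabla_\xi-s(\xi)$.

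The $\bT'$-torsor induced from $E'$ is algebraically trivial, so it has a flat connection, with connection form $\vartheta$. The connection $d+\langle s,\vartheta\rangle$ on the trivial bundle satisfies the second condition. Its $p$-curvature differs from $t^p\theta$ by a form that descends to $P\ot K[t]/t^N$.

It remains to realize this difference as the $p$-curvature of a flat line bundle on $P'\ot K[t]/t^N$. Algebraically trivial flat line bundles on $P'$ form a smooth group of dimension $2n$, and $p$-curvature is a homomorphism from it to $H^0(P,\Omega^1_P)$. By Cartier descent the kernel is open in $\Pic(P)$, so it is smooth of dimension $n$. The homomorphism is therefore smooth and surjective, which is what we need.

All obstructions thus vanish. The gerbe is torsion, since $Y\times_A\wh A$ is regular and generically a scheme. So the formal splitting algebraizes, by Grothendieck's existence theorem for proper stacks \cite{Ol}.
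\end{proof}

\sss{A local base}
Fix a closed point $a\in A$. Let $A^\sharp$ be the localization of $\wh A$ at the prime ideal $\mathfrak{m}_a[[t]]$, and put $Y^\sharp=Y\times_AA^\sharp$. The scheme $A^\sharp$ is regular and local, with residue field $\kappa(\!(t)\!)$. Setting $\hbar=1/t$ and $h=s/t$ defines a flat map $A^\sharp\to A_\hbar$.

The closed point of $A^\sharp$ maps to a generic point of the fiber of $A_\hbar$ over $a$. This fiber is a curve, finite over the $\hbar$-line. So every point of the image of $A^\sharp$ specializes to the point over $a$ with $\hbar=0$. In particular Lemma~\ref{l:D} applies over $A^\sharp$.

\begin{prop}\label{p:E}
There are vector bundles $\cE(\lambda)$ of rank $p^n$ on $Y^\sharp$, indexed by the equivariant line bundles $\lambda$ on $U$, with $\mu(\cE(\lambda))\equiv\lambda/p$ on every fiber. For a fixed equivariant line bundle $\lambda_*$, they satisfy
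\[
\cE(\lambda_1)\ot\cE(\lambda_2)^\vee\simeq\cD(\lambda_1+\lambda_*,\lambda_2+\lambda_*)|_{Y^\sharp}.
\]
\end{prop}
\begin{proof}
Let $\cS$ be an equivariant splitting over $A^\sharp$, and put $\cS_\lambda=\lambda\ot_{\cO_{U'}}\cS$. Then $\cN=\cS_{\lambda_1}\ot(\cS_{\lambda_2}^\vee)_{H_1}$ over $A^\sharp$. By Lemma~\ref{l:D}, the fibers of each $\cS_\lambda$ are projective $H_1$-modules. So $\cS_\lambda^{H_1}$ descends to a vector bundle $\cF_\lambda$ on $Y^\sharp$, and $\cD(\lambda_1,\lambda_2)=\cF_{\lambda_1}\ot\cF_{\lambda_2}^\vee$. In particular $\cF_\lambda$ has rank $p^n$.

Let $\Num$ be the quotient of $\Pic(Y^\sharp)$ by the line bundles that are numerically trivial on the closed fiber. Such bundles are numerically trivial on all fibers. For a line bundle $\lambda$, the bundle $F^*F_*\lambda$ is filtered by the tensor products of $\lambda$ with truncated symmetric powers of $\Omega^1_{Y'/S'}$, and these powers have slope zero. So $\mu(F_*\lambda)\equiv\lambda/p$. Specializing to $\hbar=0$, we obtain
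\[
\mu(\cF_{\lambda_1})-\mu(\cF_{\lambda_2})=(\lambda_1-\lambda_2)/p\quad\text{in }\Num\ot\QQ.
\]

Let $\iota$ be the involution $t\mapsto-t$, which acts trivially on $\Num$. Passing from right to left $D_{U'}$-modules changes the signs of the $p$-curvature and of $s$. So $\omega_{U'}^{-1}\ot\cS^\vee$ and $\iota^*\cS$ are sections of the same gerbe, and they differ by a line bundle on $Y^\sharp$. For projective $H_1$-modules, invariants and coinvariants agree after a twist by the modular character, which extends to $H'$. Hence there is an equivariant line bundle $\lambda_0$ such that $\cF_\lambda^\vee$ and $\iota^*\cF_{\lambda_0-\lambda}$ differ by a line bundle for all $\lambda$. It follows that
\[
2\mu(\cF_\lambda)-(2\lambda-\lambda_0)/p\in\Num.
\]

Put $\lambda_*=\frac{p+1}2\lambda_0$. Then both $2\mu(\cF_{\lambda_*})$ and $p^n\mu(\cF_{\lambda_*})$ lie in $\Num$. So $\mu(\cF_{\lambda_*})$ is the class of a line bundle $\cL_0$. Take $\cE(\lambda)=\cF_{\lambda+\lambda_*}\ot\cL_0^{-1}$.
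\end{proof}

\subsection{Properties inherited from the classical limit}

\begin{lemma}\label{l:Ebalanced}
The bundles $\cE(\lambda)$ and their duals are balanced on the geometric fibers over all points of codimension at most one in $A^\sharp$.
\end{lemma}
\begin{proof}
The conditions concern only the bundle $\cD=\cD(\lambda+\lambda_*,\lambda+\lambda_*)$. Let $b\in A_\hbar$ be the image of the given point. It has codimension at most one, and its closure meets the divisor $\{\hbar=0\}$. The intersection has codimension at most one in this divisor. So $b$ specializes to a closed point $b_0$ with $\hbar=0$ that lies over a point $a_0\in A^\circ$. Let $V$ be the restriction of $F_*\cO$ to the fiber $Y_{a_0}$ over $b_0$. We verify three open conditions for $V$.

First, every translation of $Y'_{a_0}$ extends over an \'etale neighborhood in the base, and so preserves $F_*\cO$. Hence $V$ is translation invariant. So $V$ is homogeneous if the fiber is smooth, and $\alpha(V)$ and $\beta(V)$ are homogeneous if it is nodal.

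Second, $\Psi V$ has finite support. Along $B_X$ this follows from \eqref{eq:swap}. For the smooth locus, note that $V$ is filtered by copies of the Frobenius direct image of $\cO_{Y'_{a_0}}$, by flatness. So for $x\in X^\circ_{a_0}$, the bundle $V\ot\cP_x$ is acyclic unless the Frobenius pullback of $\cP_x$ is trivial. This happens only when $px=0$.

Third, if the fiber is nodal, then $H^1(Q_j,V)=0$ for every chain. This group is $H^1(\Sigma,\cO_\Sigma)$, where $\Sigma$ is the base change of $Q_j$ along $F$. The curve $\Sigma$ is unramified over $Y'$, and its reduction is a chain $Q'_j$. Let $I$ be its nilradical. The conormal bundle in $Y'$ of the infinite chain containing $Q'_j$ is an extension of trivial bundles, so it is trivial on $Q'_j$. It maps to $I/I^2$ with finite cokernel. Therefore each $I^r/I^{r+1}$ receives a map with finite cokernel from a trivial bundle. Since $H^1(Q'_j,\cO)=0$, none of these sheaves has $H^1$.

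If the fiber over $b$ is smooth, the second condition at $b$ says that $\cD$ is homogeneous there. If it is nodal, then so is the fiber over $b_0$. The first and third conditions then pass from $b_0$ to $b$ within the discriminant.
\end{proof}

\begin{lemma}\label{l:reps}
Suppose that $p>4|\Gamma_y|^3$ for a closed point $y\in Y_a$. Then every irreducible representation of $\Gamma_y$ occurs in the fiber of $\cE(\lambda)$ at $y$ with multiplicity at least $p^n/(2|\Gamma_y|)$.
\end{lemma}
\begin{proof}
Let $\chi$ be the Brauer character of the fiber. By specialization to $\hbar=0$, the character $|\chi|^2$ is that of the fiber of $F_*\cO$. So
\[
|\chi(\gamma)|^2=\prod_{i=1}^{2n}(1+z_i+\dots+z_i^{p-1}),
\]
where the $z_i$ lift the eigenvalues of $\gamma$ on the cotangent space of the symplectic fiber. If $\gamma\neq1$, then some $z_i\neq1$, and the corresponding factor has absolute value at most $|\Gamma_y|$. Thus $|\chi(\gamma)|\leq p^n(|\Gamma_y|/p)^{1/2}$. The orthogonality relations give the bound.
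\end{proof}

\subsection{Recognizing the splitting bundles}

Suppose now that $p=mdk-1$ with $m,k\geq2$. Put
\[
\cE_+=\cE(mL_Y+mk\zeta),\qquad\cE_-=\cE(-mL_Y+mk\zeta)^\vee.
\]

\begin{prop}\label{p:recognize}
There is a line bundle $\cL_+$ on $Y^\sharp$, numerically equivalent to $L_Y^m$ on every fiber, such that
\[
p_{3*}\bigl(\cT\ot(\cL_+\boxtimes L_X^k\boxtimes\cO)\bigr)\simeq\cE_+^\vee
\]
on $Y^\sharp$. The same holds for $\cE_-$ and a line bundle $\cL_-$, after $\cP$ and $\cP^\vee$ are exchanged.
\end{prop}
\begin{proof}
On the fibers over $A^\circ$ we have $\mu(\cE_+)\equiv\frac mpL_Y$. By Lemma~\ref{l:Ebalanced} and Proposition~\ref{p:balanced}, the complex $\Phi^-(L_X^k\ot\Psi\cE_+)$ is a vector bundle over an open subset of $A^\sharp$ whose complement has codimension at least two. On the generic fiber its rank is
\[
p^n\cdot(m/p)^n\chi(L_Y)\cdot(md)^{-n}\chi(L_X)=1,
\]
since $\chi(L_X)\chi(L_Y)=d^n$. As $Y^\sharp$ is regular, its dual extends to a line bundle $\cL_+$ on $Y^\sharp$.

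By \eqref{eq:inversion}, we have $\cE_+^\vee\simeq\Phi(L_X^k\ot\Psi^-\cL_+)$ over the open subset. Both sides of the asserted isomorphism are direct images from that subset, so it holds on all of $Y^\sharp$.

On the generic fiber $\cL_+\equiv mL_Y$, and Lemma~\ref{l:slope} gives
\[
\cL_+=p\,\mu(\cE_+)-mk\zeta .
\]
This identity holds in $\Pic(Y^\sharp)\ot\QQ$, because $A^\sharp$ is regular and local and the fibers in codimension one are integral. By Proposition~\ref{p:E}, the right side is numerically equivalent to $mL_Y$ on every fiber. The proof for $\cE_-$ is the same, with $-\zeta$ in place of $\zeta$.
\end{proof}

\section{Flatness and the equivalence}

We now prove Theorem~\ref{thm:general}. The statements to be proved over $\CC$ are constructible conditions on $\Spec\sfR$, and we are free to shrink $\Spec\sfR$ first. So it suffices to prove each of them at one closed point.

We make our choices in the following order. First we fix $\sfR$. Then we fix a bound $m_0$ from Lemma~\ref{l:serre}, for the finitely many complexes that occur, and an integer $m\geq m_0$. Finally, by Dirichlet's theorem, we take a large prime $p=mdk-1$ with $k\geq m_0$, and a point $\sfR\to\overline{\mathbb{F}}_p$.

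\subsection{Flatness}

Apply Lemma~\ref{l:serre} to $\cT$, viewed over the third factor, with $\epsilon<2^{-n-1}/|\Gamma|$ for all stabilizers $\Gamma$.

\begin{lemma}\label{l:output}
Let $a\in A$ and $y\in Y_a$ be closed points.
\begin{enumerate}
\item Let $(y_1,x)\in Y_a\times X_a$ be a closed point with $y_1$ ordinary. Then the fiber of $\Tor_1^{\cO_Y}(\cT,\kappa(y))$ at $(y_1,x)$ has no nonzero $\Gamma_x$-invariants.
\item For every irreducible representation of $\Gamma_y$, the corresponding isotypic part of $\cT\ot\kappa(y)$ has support of dimension $2n$.
\end{enumerate}
Moreover, the direct image in Proposition~\ref{p:recognize} equals the derived direct image.
\end{lemma}
\begin{proof}
Put $\cM=\cL_+\boxtimes L_X^k$. By Lemma~\ref{l:serre}(1), the derived fiber of $Rp_{3*}(\cT\ot\cM)$ at a geometric point $v$ of the closed fiber of $Y^\sharp$ has cohomology
\[
H^0\bigl(\Tor_j(\cT,\kappa(v))\ot\cM\bigr)
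\]
in degree $-j$, and none in positive degrees. So the higher direct images vanish, and the complex is the vector bundle $\cE_+^\vee$.

The group for $j=1$ is therefore zero. Since stabilizers act trivially on $L_X$, Lemma~\ref{l:serre}(2) gives (1). By Lemma~\ref{l:reps}, each isotypic part of the group for $j=0$ has dimension at least $p^n/(2|\Gamma_y|)>\epsilon(mk)^n$. So Lemma~\ref{l:serre}(3) gives (2).
\end{proof}

\begin{prop}\label{p:flat}
The sheaves $\cP$ and $\cP^\vee$ are flat over $X$ and over $Y$.
\end{prop}
\begin{proof}
We work in characteristic $p$, and fix a closed point $a\in A$.

\emph{Step 1: both sheaves are MCM at the generic points of $X_a\times Y_a$.}
By Lemma~\ref{l:output}(1), $\cT$ is flat over the third factor wherever the first two coordinates are ordinary. So it is MCM at a general closed point $(y_1,x,y_3)$ of any component of $Y_a\times X_a\times Y_a$.

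For $i=1,3$, choose a tuple $\tau_i$ of $n$ functions near $y_i$ that restrict to coordinates on the reduced fiber. Then $\wh\cO_{Y,y_i}$ is finite and free over $\wh\cO_{A,a}[[\tau_i]]$. Its rank is the multiplicity $e_i$ of the fiber at $y_i$. Multiplicities are bounded over $\sfR$, so we may assume that they are less than $p$.

The completed stalks of $\cP^\vee$ at $(y_1,x)$ and of $\cP$ at $(x,y_3)$ give reflexive modules of ranks $e_1$ and $e_3$ over the regular ring $\wh\cO_{X,x}[[\tau_1,\tau_3]]$. The reflexive hull of their tensor product is the completed stalk of $\cT$, which is free. By Lemma~\ref{l:tensor}, both modules are free.

\emph{Step 2: $\cP^\vee$ is MCM at the generic points of $Y_a\times\{x\}$, for every closed point $x\in X_a$.}
Suppose that $\cP^\vee$ is MCM at $(y_1,x)$, with $y_1$ ordinary. For $y\in Y_a$ let $N_{x,y}$ be the fiber of $\Tor_1^{\cO_Y}(\cP,\kappa(y))$ at $x$. By \eqref{eq:T} and Lemma~\ref{l:output}(1),
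\begin{equation}\label{eq:test}
\bigl(\cP^\vee|_{(y_1,x)}\ot N_{x,y}\bigr)^{\Gamma_x}=0 .
\end{equation}
By Step 1 this applies to general points $x$ of $X_a$, which are ordinary. So $\cP$ is flat over $Y$ at the generic points of $X_a\times\{y\}$, for every closed point $y$. The fiber is zero-dimensional at these points, so $\cP$ is MCM there. The claim is a symmetric version of this statement.

\emph{Step 3: flatness everywhere.}
By Step 1, formula \eqref{eq:T} holds at the generic points of $Y_a\times X_a\times\{y\}$. So Lemma~\ref{l:output}(2) says that each irreducible representation of $\Gamma_y$ occurs in $\cP_y$ at the generic point of some component of $X_a$. By symmetry, each irreducible representation of $\Gamma_x$ occurs in $\cP^\vee_x$ at the generic point of some component of $Y_a$.

By Step 2, we may apply \eqref{eq:test} at a general point $y_1$ of that component. It follows that $N_{x,y}$ contains no irreducible representation at all. Thus $\cP$ is flat over $Y$. The other three statements follow by symmetry.
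\end{proof}

\subsection{The equivalence}

Proposition~\ref{p:flat} holds over $\CC$, so the map \eqref{eq:trace} is defined over all of $A$. Let $\cC$ be its cone.

\begin{prop}\label{p:cone}
We have $\cC=0$.
\end{prop}
\begin{proof}
Shrink $\Spec\sfR$ so that flatness holds over $\sfR$ and the cohomology sheaves of $\cC$ are flat over $\sfR$. Put
\[
N=Y\times_AX\times_AX\times_AY,\qquad\cF=\cP^\vee_{12}\ot\cC_{23}\ot\cP_{34}.
\]
Make our choices again, so that $m_0$ also works for $\cF$, $\cT$ and $\cO_Y$, viewed over $A$. Fix a closed point $a\in A$ in characteristic $p$. Put $\cM=\cL_+\boxtimes L_X^k\boxtimes L_X^k\boxtimes\cL_-$ on $N^\sharp=N\times_AA^\sharp$.

By Proposition~\ref{p:recognize} and Lemma~\ref{l:output}, $R\Gamma(N^\sharp,\cF\ot\cM)$ is the cone of a map
\begin{equation}\label{eq:final}
R\Gamma(Y^\sharp,\cE_+^\vee\ot\cE_-^\vee)\longrightarrow R\Gamma\bigl(\cT\ot(\cL_+\boxtimes L_X^{2k}\boxtimes\cL_-)\bigr)[-n].
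\end{equation}
The target is a free $\cO(A^\sharp)$-module in degree $n$, by Lemma~\ref{l:serre}(1) and the flatness of $\cT$ over $A$.

By Proposition~\ref{p:E} and Lemma~\ref{l:D}, the bundle $\cE_+\ot\cE_-$ specializes at $\hbar=0$ to $F_*L_Y^{2m}$. This has no higher cohomology on fibers. By semicontinuity and Serre duality, the source of \eqref{eq:final} is also a free module in degree $n$.

By Proposition~\ref{p:equiv1}, the map \eqref{eq:final} is an isomorphism outside codimension two. Since both modules are free, it is an isomorphism.

Hence $R\Gamma(\cF_a\ot\cM)=0$, where $\cF_a$ is the derived fiber at the closed point. By Lemma~\ref{l:serre}(1), each $\cH^j(\cF_a)\ot\cM$ has no nonzero sections. By flatness,
\[
\cH^j(\cF_a)=\cP^\vee_{12}\ot\cH^j(\cC_a)\ot\cP_{34}.
\]
Let $x,x'\in X_a$ be closed points. Lemma~\ref{l:serre}(2) shows that the fiber of this sheaf at $(y_1,x,x',y_4)$ has no $\Gamma_x\times\Gamma_{x'}$-invariants whenever $y_1$ and $y_4$ are ordinary. By Step 3 of the previous proof, every irreducible representation of $\Gamma_x\times\Gamma_{x'}$ occurs in $\cP^\vee|_{(y_1,x)}\ot\cP|_{(x',y_4)}$ for suitable ordinary points $y_1$ and $y_4$. So $\cH^j(\cC_a)$ vanishes at $(x,x')$. As $a$, $j$, $x$ and $x'$ were arbitrary, $\cC=0$.
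\end{proof}

\sss{Conclusion of the proof of Theorem~\ref{thm:general}}
We return to $\CC$. By Proposition~\ref{p:cone} and its symmetric versions, the kernels $\cP$ and $\cP^\vee[n]$ are inverse under convolution over $A$. This proves (2), and flatness is Proposition~\ref{p:flat}.

It remains to see that $\cP$ is MCM. By Grothendieck duality, the right adjoint of $\Phi$ is $V\mapsto\Psi(V^\vee)^\vee$, where the duals are derived. This adjoint must agree with the inverse $\Psi^-[n]$. Apply both functors to the direct image of $\CC$ under a point $y:\Spec\CC\to Y$. We find that the derived dual of the sheaf $\cP_y$ on the smooth stack $X$ is a shift of the sheaf $\cP^\vee_y$. So $\cP_y$ is Cohen--Macaulay, and its support is the whole fiber. Since $\cP$ is flat over $Y$, it is MCM. \qed

\appendix

\section{Two lemmas on coherent sheaves}

\subsection{Uniform Serre vanishing}

We work over the ring $\sfR$ of Section~\ref{ss:spread}. By Kresch--Vistoli \cite{KV}, $X$ and $Y$ have finite flat covers by schemes that are projective over $A$. We assume that these covers are defined over $\sfR$ and that their degrees are invertible in $\sfR$.

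Let $N$ be a fiber product over $A$ of $r$ stacks, each equal to $X$ or $Y$, and write $L_1,\dots,L_r$ for their ample line bundles. Let $V$ be $A$, $X$ or $Y$. Let $\cF$ be a bounded complex on $N\times_AV$ whose cohomology sheaves are coherent and flat over $\sfR$.

\begin{lemma}\label{l:serre}
For every $\epsilon>0$ there is an integer $m_0\geq2$ with the following property. Let $v$ be a geometric point of $V$, of any characteristic. Let $\cH$ be a $\Gamma_v$-isotypic part of a cohomology sheaf of the derived fiber $\cF_v$. Let $\cM\equiv L_1^{m_1}\boxtimes\dots\boxtimes L_r^{m_r}$ be a line bundle on $N_v$, with all $m_i\geq m_0$. Then:
\begin{enumerate}
\item $H^i(\cH\ot\cM)=0$ for $i>0$.
\item If $H^0(\cH\ot\cM)=0$, then no fiber of $\cH\ot\cM$ has nonzero invariants under its stabilizer.
\item If the support of $\cH$ has dimension less than $rn$, then $h^0(\cH\ot\cM)\leq\epsilon\prod_im_i^n$.
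\end{enumerate}
\end{lemma}
\begin{proof}
Let $f$ be the product of the finite flat covers. Then $\cH\ot\cM$ is a direct summand of $f_*f^*(\cH\ot\cM)$. Since $V$ is smooth over $\sfR$, the derived fibers have bounded amplitude. By generic flatness and noetherian induction, the sheaves $f^*\cH$ form a bounded family over $\sfR$. The numerically trivial line bundles on the fibers of a projective morphism also form a bounded family \cite[Expos\'e XIII, \S4]{SGA6}. Serre vanishing on a product of projective spaces gives (1).

After increasing $m_0$, part (1) shows that the direct image of $\cH\ot\cM$ on the coarse space is $0$-regular, hence globally generated. If it has no sections, it is zero. This gives (2), since taking invariants is exact.

Finally, $h^0(\cH\ot\cM)\leq\chi(f^*\cH\ot f^*\cM)$. The right side is one of finitely many polynomials in the $m_i$. Each has degree at most $n$ in every variable, and total degree at most the dimension of the support. This gives (3).
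\end{proof}

\subsection{Reflexive tensor products}

\begin{lemma}\label{l:tensor}
Let $M_1$ and $M_2$ be reflexive modules over a regular local ring, whose ranks are invertible in the ring. If the reflexive hull of $M_1\ot M_2$ is free, then $M_1$ and $M_2$ are free.
\end{lemma}
\begin{proof}
Let $M$ be the reflexive hull. Where both modules are locally free, the partial trace makes $\End(M_1)$ a direct summand of $\End(M)$. The complement of this locus has codimension at least two and both modules are reflexive, so the splitting extends. Hence $\End(M_1)$ is free. A reflexive module over a regular local ring with free endomorphism module is itself free, by Auslander--Goldman \cite[Theorem 4.4]{AG}. The same argument applies to $M_2$.
\end{proof}

\begin{thebibliography}{AHLH}

\bibitem[Al]{Al} J.~Alper, \emph{Good moduli spaces for Artin stacks}, Ann. Inst. Fourier 63 (2013).

\bibitem[AHLH]{AHLH} J.~Alper, D.~Halpern-Leistner and J.~Heinloth, \emph{Existence of moduli spaces for algebraic stacks}, Invent. Math. 234 (2023).

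\bibitem[Ar]{Ar} D.~Arinkin, \emph{Autoduality of compactified Jacobians for curves with plane singularities}, J. Algebraic Geom. 22 (2013).

\bibitem[AF]{AF} D.~Arinkin and R.~Fedorov, \emph{Partial Fourier--Mukai transform for integrable systems with applications to Hitchin fibration}, Duke Math. J. 165 (2016).

\bibitem[AG]{AG} M.~Auslander and O.~Goldman, \emph{Maximal orders}, Trans. Amer. Math. Soc. 97 (1960).

\bibitem[BKV]{BKV} D.~Baraglia, M.~Kamgarpour and R.~Varma, \emph{Complete integrability of the parahoric Hitchin system}, arXiv:1608.05454.

\bibitem[BD]{BD} A.~Beilinson and V.~Drinfeld, \emph{Quantization of Hitchin's integrable system and Hecke eigensheaves}, preprint.

\bibitem[BB]{BB} R.~Bezrukavnikov and A.~Braverman, \emph{Geometric Langlands correspondence for $\cD$-modules in prime characteristic: the $GL(n)$ case}, arXiv:math/0602255.

\bibitem[BFG]{BFG} R.~Bezrukavnikov, M.~Finkelberg and V.~Ginzburg, \emph{Cherednik algebras and Hilbert schemes in characteristic $p$}, Represent. Theory 10 (2006).

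\bibitem[BK]{BK} R.~Bezrukavnikov and D.~Kaledin, \emph{McKay equivalence for symplectic resolutions of quotient singularities}, Proc. Steklov Inst. Math. 246 (2004).

\bibitem[BMR]{BMR} R.~Bezrukavnikov, I.~Mirkovi\'c and D.~Rumynin, \emph{Localization of modules for a semisimple Lie algebra in prime characteristic}, Ann. of Math. 167 (2008).

\bibitem[BH]{BH} I.~Biswas and N.~Hoffmann, \emph{The line bundles on moduli stacks of principal bundles on a curve}, Doc. Math. 15 (2010).

\bibitem[BLR]{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[BM]{BM} T.~Bridgeland and A.~Maciocia, \emph{Fourier--Mukai transforms for K3 and elliptic fibrations}, J. Algebraic Geom. 11 (2002).

\bibitem[BuK]{BuK} I.~Burban and B.~Kreu{\ss}ler, \emph{Fourier--Mukai transforms and semi-stable sheaves on nodal Weierstra{\ss} cubics}, J. Reine Angew. Math. 584 (2005).

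\bibitem[CZ]{CZ} T.-H.~Chen and X.~Zhu, \emph{Geometric Langlands in prime characteristic}, Compos. Math. 153 (2017).

\bibitem[DT]{DT} G.~Dhillon and J.~Taylor, \emph{Tame local Betti geometric Langlands}, arXiv:2501.14157.

\bibitem[DP]{DP} R.~Donagi and T.~Pantev, \emph{Langlands duality for Hitchin systems}, Invent. Math. 189 (2012).

\bibitem[Fa]{Fa} G.~Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. 2 (1993).

\bibitem[FZ]{FZ} A.~Fernandez Herrero and S.~Zhang, \emph{Meromorphic Hodge moduli spaces for reductive groups in arbitrary characteristic}, arXiv:2307.16755.

\bibitem[GLC]{GLC} D.~Gaitsgory, S.~Raskin et al., \emph{Proof of the geometric Langlands conjecture I--V}, preprints, 2024.

\bibitem[GO]{GO} P.~Gothen and A.~Oliveira, \emph{Topological mirror symmetry for parabolic Higgs bundles}, arXiv:1707.08536.

\bibitem[GS]{GS} M.~Groechenig and S.~Shen, \emph{Complex K-theory of moduli spaces of Higgs bundles}, preprint, 2022.

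\bibitem[HT]{HT} T.~Hausel and M.~Thaddeus, \emph{Mirror symmetry, Langlands duality, and the Hitchin system}, Invent. Math. 153 (2003).

\bibitem[Ka]{Ka} D.~Kaledin, \emph{Derived equivalences by quantization}, Geom. Funct. Anal. 17 (2008).

\bibitem[Ko]{Ko} J.~Koll\'ar, \emph{Higher direct images of dualizing sheaves I}, Ann. of Math. 123 (1986).

\bibitem[KV]{KV} A.~Kresch and A.~Vistoli, \emph{On coverings of Deligne--Mumford stacks and surjectivity of the Brauer map}, Bull. London Math. Soc. 36 (2004).

\bibitem[KT]{KT} D.~Kubrak and R.~Travkin, \emph{Resolutions with conical slices and descent for the Brauer group classes of certain central reductions of differential operators in characteristic $p$}, Int. Math. Res. Not. (2021).

\bibitem[Ku]{Ku} K.~K\"unnemann, \emph{Projective regular models for abelian varieties, semistable reduction, and the height pairing}, Duke Math. J. 95 (1998).

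\bibitem[La]{La} A.~Larsen, \emph{Fourier duality on compactified Prym fibrations}, arXiv:2609.31604.

\bibitem[LNY]{LNY} P.~Li, D.~Nadler and Z.~Yun, \emph{Functions on the commuting stack via Langlands duality}, arXiv:2301.02618.

\bibitem[MSY]{MSY} D.~Maulik, J.~Shen and Q.~Yin, \emph{Dualizable abelian fibrations}, arXiv:2602.19318.

\bibitem[MN]{MN} V.~B.~Mehta and M.~V.~Nori, \emph{Semistable sheaves on homogeneous spaces and abelian varieties}, Proc. Indian Acad. Sci. Math. Sci. 93 (1984).

\bibitem[MRV]{MRV} M.~Melo, A.~Rapagnetta and F.~Viviani, \emph{Fourier--Mukai and autoduality for compactified Jacobians II}, Geom. Topol. 23 (2019).

\bibitem[Mu1]{Mu1} S.~Mukai, \emph{Semi-homogeneous vector bundles on an abelian variety}, J. Math. Kyoto Univ. 18 (1978).

\bibitem[Mu2]{Mu2} S.~Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. 81 (1981).

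\bibitem[Mum]{Mum} D.~Mumford, \emph{An analytic construction of degenerating abelian varieties over complete rings}, Compos. Math. 24 (1972).

\bibitem[Ng\^o]{Ngo} B.~C.~Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).

\bibitem[Ol]{Ol} M.~Olsson, \emph{On proper coverings of Artin stacks}, Adv. Math. 198 (2005).

\bibitem[PT]{PT} T.~P\u{a}durariu and Y.~Toda, \emph{The Dolbeault geometric Langlands conjecture via limit categories}, preprint, 2025.

\bibitem[SY]{SY} J.~Sempliner and X.~Yang, \emph{On the normality of the commuting scheme}, arXiv:2609.27360.

\bibitem[SGA6]{SGA6} P.~Berthelot, A.~Grothendieck and L.~Illusie, \emph{Th\'eorie des intersections et th\'eor\`eme de Riemann--Roch}, Lecture Notes in Math. 225, Springer, 1971.

\bibitem[To1]{To1} Y.~Toda, \emph{A proof of Dolbeault geometric Langlands for $\mathrm{GL}_2$ with reduced spectral curves}, arXiv:2602.09359.

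\bibitem[To2]{To2} Y.~Toda, \emph{The Dolbeault geometric Langlands correspondence for type A groups beyond the elliptic locus}, arXiv:2606.28878.

\bibitem[To3]{To3} Y.~Toda, \emph{The Dolbeault geometric Langlands-type conjecture for smooth surfaces}, arXiv:2611.33778.

\bibitem[Tr]{Tr} R.~Travkin, \emph{Quantum geometric Langlands correspondence in positive characteristic: the $GL_N$ case}, Duke Math. J. 165 (2016).

\bibitem[Yun]{Yun} Z.~Yun, \emph{Towards a global Springer theory III: endoscopy and Langlands duality}, arXiv:0904.3372.

\end{thebibliography}

\end{document}
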